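\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\opt}{\text{\sc opt}}
\newcommand{\mr}{\text{\sc mr}}

\title{Universal Algorithms Against the Best Tree:\\
Regret for Steiner Tree and Minimum-Distortion Embedding}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{universal} algorithm commits to one solution before it learns which requests will appear. Ganesh, Maggs, and Panigrahi compared such algorithms with the best universal solution for the same instance, and obtained constant guarantees for clustering. They suggested that this benchmark might also lower the ratios of the classical universal problems. We confirm this for universal Steiner tree in metric spaces, where the usual ratio is $\Omega(\log n)$. We compute a tree that costs at most $O(1)\cdot\opt(S)+O(\log^2 n)\cdot\mr$ on every terminal set $S$, where $\mr$ is the minimum regret of any tree.

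The same algorithm handles the multiplicative benchmark. Given any metric that embeds into a tree with distortion $c$, it finds an embedding with distortion $O(c^5)$ in polynomial time. The best previous polynomial-time bound we know is $(c\log n)^{O(\sqrt{\log\Delta})}$, where $\Delta$ is the spread (B\u{a}doiu, Indyk, and Sidiropoulos, 2007). As a corollary, any metric that embeds into the line with distortion $c$ can be efficiently embedded into the line with distortion $c^{O(1)}$.
\end{abstract}

\section{Introduction}

In a \emph{universal} problem, the algorithm sees every request that might appear and fixes a solution. An adversary then picks the requests that do appear, and the algorithm pays for the part of its solution that they use. For example, a content provider may install one distribution tree over all of its sites, and later pay for the branches that lead to the subscribers of each broadcast. This is the universal Steiner tree problem \cite{JLNRS}.

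The traditional goal is to be within a factor $\alpha$ of the optimum for every realization. For Steiner tree in an $n$-point metric, $\alpha=O(\log^2 n)$ is achievable \cite{GHR}, and some metrics force $\alpha=\Omega(\log n)$ \cite{JLNRS}. Such bounds say little about a particular network, which may have a far better universal tree than the worst case allows. One would like an algorithm that finds a good tree whenever there is one.

Ganesh, Maggs, and Panigrahi \cite{GMP} made this goal precise through \emph{regret}, the largest amount by which a solution exceeds the optimum over all realizations. They gave constant guarantees for $k$-median, $k$-means, and $k$-center relative to the minimum regret. They also remarked that paying a multiple of the minimum regret might reduce the large values of $\alpha$ known for other universal problems. This paper shows that for Steiner tree it reduces $\alpha$ to a constant.

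The main obstacle is already present for metrics that are within a constant factor of a tree metric. To our knowledge, no polynomial-time algorithm was known to find a constant-distortion tree for every such metric. We give one, and we make it robust enough to handle regret.

\subsection{Problem Definitions and Results}

The input is a metric $(X,d)$ on $n\ge2$ points. An edge $xy$ has length $d(x,y)$, and $w(F)$ is the total length of an edge set $F$. For a spanning tree $T$ of $X$, we write $d_T$ for distances in $T$.

\paragraph{Universal Steiner Tree.}
Fix a root $\rho\in X$. For $S\subseteq X$, let $T(S)$ be the length of the union of the paths in $T$ from $S$ to $\rho$. Let $\opt(S)$ be the length of the shortest tree on a subset of $X$ that contains $S\cup\{\rho\}$. The \emph{regret} of $T$ is $\max_S\,[T(S)-\opt(S)]$, and $\mr$ is the least regret of any spanning tree. Following \cite{GMP}, $T$ is \emph{$(\alpha,\beta)$-approximate} if $T(S)\le\alpha\cdot\opt(S)+\beta\cdot\mr$ for all $S$.

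\begin{theorem}\label{thm:regret}
There is a deterministic polynomial-time $(O(1),O(\log^2 n))$-approximate algorithm for universal Steiner tree.
\end{theorem}

\paragraph{Embedding into Trees.}
A spanning tree $T$ is also a universal solution for Steiner forest, in which each realized pair is joined along $T$. Its worst ratio to the optimum is exactly its \emph{stretch} $\max_{x\ne y}d_T(x,y)/d(x,y)$. Competing with the best ratio for the instance therefore means approximating the minimum stretch.

A \emph{tree metric} on $X$ is the distance function of a weighted tree whose vertex set contains $X$. The \emph{tree distortion} of $(X,d)$ is the least $c$ such that $d\le t_0\le c\cdot d$ for some tree metric $t_0$. It is at most the minimum stretch.

\begin{theorem}\label{thm:embed}
There is a deterministic polynomial-time algorithm that, given a metric of tree distortion $c$, outputs a spanning tree of stretch $O(c^5)$.
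\end{theorem}

The bound does not depend on $n$ or on the spread $\Delta$, the ratio of the largest distance to the smallest. The previous bound was $(c\log n)^{O(\sqrt{\log\Delta})}$ \cite{BIS}.

\begin{corollary}\label{cor:line}
Given a metric that embeds into the line with distortion $c$, one can find in polynomial time an embedding into the line with distortion $c^{O(1)}$.
\end{corollary}

For the line a polynomial loss is necessary, since the optimal distortion is NP-hard to approximate within a factor polynomial in $n$ \cite{BCIS}. We do not prove matching lower bounds for Theorems~\ref{thm:regret} and~\ref{thm:embed}.

\subsection{Techniques}

The two obvious trees both fail. Join $\rho$ to every other point by a spoke of length $1$, and join these points in a path with edges of length $1-1/n$. The star has regret at most $1$, but a minimum spanning tree follows the path and pays $\Omega(n)$ for one terminal. Next, take points $0,\dots,n-1$ with $d(i,j)=|i-j|^{1-\epsilon}$ and $\rho=0$. The regret of the path tends to $0$ with $\epsilon$, but the shortest path tree is a star of length $\Omega(n^2)$.

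We compute a \emph{height} for every point and output the tree that records how the superlevel sets of the height merge. If the height is Lipschitz, this tree expands distances by a bounded factor. It avoids contracting them if the height increases steadily along the branches of a good tree. The distance from a root does not have this property, because a constant-factor error at a large scale can erase the slope at all smaller scales.

We therefore find the heights with a linear program (LP). Some points act as bottlenecks, and the LP requires the height to increase as we pass them. This needs a direction of travel, which the metric does not determine. We choose one by naming a \emph{source} in each single-linkage cluster. A source may be misplaced, but only by a distance proportional to the threshold that defines its cluster. Since one LP covers all scales, these errors add up as a geometric series and do not multiply from scale to scale.

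To handle regret, we prove that in a minimum regret tree all edges are bottlenecks, apart from a set of length $O(\log n)\cdot\mr$. The LP may waive slope requirements at a price, and we buy a cheap forest to repair the distances that are lost.

\subsection{Related Work}

Jia et al.\ \cite{JLNRS} introduced universal Steiner trees, and Gupta, Hajiaghayi, and R\"acke \cite{GHR} gave the $O(\log^2n)$ ratio for metrics. For spanning trees of a given graph, Busch et al.\ \cite{BCFHHR} obtained $O(\log^7 n)$. These results have $\beta=0$. Regret has also been studied when the terminals are known and the edge costs lie in intervals \cite{KZ,GMP2,KMN}, which is a different kind of uncertainty. The plan of solving an LP for the regret and rounding it follows \cite{GMP}, though our LP is different.

For unweighted graphs, the tree distortion can be approximated within a constant \cite{BIS,CDNRV}. Nayyeri and Raichel \cite{NR} treat general metrics, in time exponential in a function of the distortion and the doubling dimension. Building a tree from the superlevel sets of a distance function goes back to Gromov \cite{Gromov}, and it underlies the layering method of \cite{CDNRV}. Our separating points are a multi-scale form of Manning's bottleneck property \cite{Manning}. The sources and the LP for the heights are, to our knowledge, new.

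\medskip\noindent\textbf{Roadmap.}
Section~\ref{sec:fit} gives the algorithm behind both theorems. Section~\ref{sec:embed} derives Theorem~\ref{thm:embed} and Corollary~\ref{cor:line}, and Section~\ref{sec:regret} derives Theorem~\ref{thm:regret}.

\section{Fitting a Tree Metric}\label{sec:fit}

Let $M$ be a spanning tree of $X$ and let $K\ge1$. An edge $e$ of $M$ is \emph{$K$-narrow} if the following holds for all $x,y$ on different sides of $e$: one of $x,y$ is within $M$-distance $K\,d(x,y)$ of both ends of $e$. The other edges are \emph{$K$-wide}. If $M$ has stretch at most $K$, then all its edges are $K$-narrow.

This section proves the following theorem. Powers of two may have negative exponents, and an isolated point counts as a component of a forest.

\begin{theorem}\label{thm:fit}
Let $K\ge1$ be a power of two and let $\Lambda=2^{14}K^5$. In polynomial time one can compute a tree metric $\tau$ on $X$ and, for each power of two $r$, a forest $D_r$, with the following properties. Call a pair $u,v$ \emph{$r$-collapsed} if $\tau(u,v)\le r$ and $d(u,v)>20r$.
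\begin{enumerate}
\item[(i)] $\tau\le3\Lambda d$.
\item[(ii)] The points of an $r$-collapsed pair are both within distance $82r$ of one component of $D_r$. If no pair is $r$-collapsed, then $D_r$ has no edges.
\item[(iii)] Suppose $X$ has a spanning tree $M$ whose $K$-wide edges have total length $Z$. Then $w(D_r)=O(Z)$ for all $r$, and no pair is $r$-collapsed when $r>8Z$.
\end{enumerate}
\end{theorem}

The algorithm does not know $M$ or $Z$. We fix them for the analysis, and we set
\[
L=64K^2,\qquad A=128K^3,\qquad\text{so that}\qquad LK=A/2,\quad \Lambda=128K^2A.
\]

\subsection{Preliminaries}

\paragraph{Chains and Components.}
A \emph{chain} is a sequence of points, and its \emph{steps} are the consecutive pairs. In a \emph{$g$-chain} every step has length at most $g$. The \emph{$g$-components} are the classes of points joined by $g$-chains. The \emph{levels} are the powers of two from $g_{\min}$ to $g_{\max}$, where $g_{\min}$ is the largest one below the minimum distance and $g_{\max}$ is the smallest one above the diameter. We write $B(x,r)$ for the closed ball.

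\paragraph{Separation.}
For $a\in X$, let $G_a$ be the graph on $X$ in which $xy$ is an edge if
\[
K\,d(x,y)<\min\{d(a,x),d(a,y)\}.
\]
We say that $a$ \emph{separates} $x$ from $y$ if they lie in different components of $G_a$. Since $a$ is isolated in $G_a$, it separates itself from every other point.

\begin{fact}\label{fact:sep}
If $a$ separates $x$ from $y$, then one of $x,y$ is within $K\,d(x,y)$ of $a$. Moreover, every chain from $x$ to $y$ has a step whose ends are separated by $a$.
\end{fact}

Let $t(x,y)$ be the total length of the narrow edges on the $M$-path from $x$ to $y$.

\begin{lemma}\label{lem:basic}
For all $x,y$ we have $t(x,y)\le2K\,d(x,y)$. If $x,y$ are on different sides of a narrow edge $e$, then:
\begin{enumerate}
\item[(a)] each end of $e$ separates $x$ from $y$;
\item[(b)] every $g$-chain from $x$ to $y$ has a point within $M$-distance $Kg$ of both ends of $e$. In particular, if there is such a chain, then $e$ has length at most $Kg$.
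\end{enumerate}
\end{lemma}
\begin{proof}
Each narrow edge of the $M$-path lies in its first or its last $K\,d(x,y)$ units of length, which bounds $t$. If $a$ is an end of $e$, then no edge of $G_a$ joins the two sides of $e$, which gives (a). For (b), apply the definition of a narrow edge to a step that crosses $e$.
\end{proof}

The next lemma says that a separating point is close to the $M$-path when distance is measured by $t$.

\begin{lemma}\label{lem:nearpath}
Suppose $x,y$ are joined by a $g$-chain and $a$ separates them. Then the narrow edges with $a$ on one side and both $x,y$ on the other have total length at most $8K^3g$.
\end{lemma}
\begin{proof}
Let $e$ be such an edge. Suppose the chain visits $a$'s side of $e$. Let $p$ be the point before the first visit and $q$ the point after the last. Both are within $(K+1)g$ of each end of $e$, so $d(p,q)\le4Kg$. Go directly from $p$ to $q$.

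In either case we have a $4Kg$-chain from $x$ to $y$ that avoids $a$'s side. By Fact~\ref{fact:sep} it has a point $z$ with $d(a,z)\le4K^2g$. The edge $e$ lies on the $M$-path from $a$ to $z$, and $t(a,z)\le8K^3g$. So both ends of $e$ are within $t$-distance $8K^3g$ of $a$. All the edges in question lie on one path starting at $a$, and the bound follows.
\end{proof}

\subsection{Fitting a Tree Metric: The Linear Program}

\paragraph{Sources.}
We choose a \emph{source} $s(C)\in C$ for each component $C$ at each level, from the top level down. The source of $X$ at level $g_{\max}$ is arbitrary. Let $C$ be a $g$-component and $C'\subseteq C$ a $g/2$-component. Take any $g$-chain from $s(C)$ to $C'$, and let $x$ be its first point with $d(x,C')\le2Kg$. Let $s(C')$ be a point of $C'$ nearest to $x$.

\begin{lemma}\label{lem:source}
Let $s=s(C)$ and $s'=s(C')$. For every $v\in C'$,
\[
t(s,s')+t(s',v)\le t(s,v)+10K^2g.
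\]
\end{lemma}
\begin{proof}
The quantity $t(s,s')+t(s',v)-t(s,v)$ is twice the length of the narrow edges with $s'$ on one side and both $s,v$ on the other. These edges lie on one path starting at $s'$. It suffices to show that both ends of each such edge $e$ are within $t$-distance $5K^2g$ of $s'$.

We have $t(x,s')\le4K^2g$. If $x$ and $s'$ are on different sides of $e$, we are done. Otherwise the chain from $s$ to $x$ crosses $e$, so it has a point $z$ within $M$-distance $Kg$ of both ends of $e$. A $g/2$-chain from $s'$ to $v$ also crosses $e$, so $C'$ has a point within $Kg/2$ of both ends. Hence $d(z,C')\le2Kg$, and $z=x$ by the choice of $x$. The ends of $e$ are then within $t$-distance $4K^2g+Kg$ of $s'$.
\end{proof}

\paragraph{Constraints.}
Each point $x$ has a \emph{height} $h(x)\in\mathbb R$ and a \emph{penalty} $\mu(x)\ge0$. The LP minimizes $\mu(X)=\sum_x\mu(x)$. It requires
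\begin{equation}\label{eq:lip}
|h(x)-h(y)|\le L\,d(x,y)\qquad\text{for all }x,y.
\end{equation}
For every level $g$, every $g$-component $C$ with source $s$, and every $v\in C\setminus\{s\}$, it has three more kinds of constraints. For each point $a$ that separates $v$ from $s$,
\begin{align}
h(v)-h(a)&\ge-Ag,\label{eq:mono}\\
h(v)-h(a)&\ge d(a,v)-\mu\big(B(v,d(a,v))\big)-Ag.\label{eq:slope}
\end{align}
Finally, fix a $g$-chain from $s$ to $v$. \emph{Mark} each point of it that is within $Kg$ of some point separating $v$ from $s$. Both $s$ and $v$ are marked. Whenever $x$ is marked and $x'$ is the next marked point,
\begin{equation}\label{eq:nojump}
h(x')-h(x)\le Ag.
\end{equation}
Constraint \eqref{eq:slope} makes the height rise past separating points, and \eqref{eq:nojump} stops it from rising much anywhere else. The LP has polynomial size.

Let $\mu^*(x)$ be the total length of the wide edges at $x$, so that $\mu^*(X)=2Z$.

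\begin{lemma}\label{lem:feasible}
The LP has a feasible solution with $\mu=\mu^*$. Hence its optimum is at most $2Z$.
\end{lemma}
\begin{proof}
Let $s_g(v)$ be the source of the $g$-component of $v$, so $s_{g_{\min}}(v)=v$. We take as heights
\[
H(v)=\sum_{g>g_{\min}}t\big(s_g(v),s_{g/2}(v)\big).
\]
Let $C$ be a $g$-component with source $s$. The terms for levels above $g$ have the same sum $H_C$ for all $v\in C$. Apply Lemma~\ref{lem:source} at levels $g,g/2,\dots$ for an upper bound, and the triangle inequality for a lower bound. This gives
\begin{equation}\label{eq:H}
0\le H(v)-H_C-t(s,v)\le20K^2g\qquad\text{for all }v\in C.
\end{equation}
In particular, $|H(x)-H(y)|\le t(x,y)+20K^2g$ for $x,y\in C$.

\emph{Constraint \eqref{eq:lip}.} Take the level $g$ with $d(x,y)\le g<2d(x,y)$. Then $|H(x)-H(y)|\le(2K+40K^2)\,d(x,y)\le L\,d(x,y)$.

\emph{Constraints \eqref{eq:mono} and \eqref{eq:slope}.} By Fact~\ref{fact:sep}, $a$ is within $Kg$ of some $a_0\in C$. Using \eqref{eq:lip}, \eqref{eq:H}, and $t(a,a_0)\le2K^2g$,
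\[
H(a)\le H(a_0)+LKg\le H_C+t(s,a)+86K^3g.
\]
Lemma~\ref{lem:nearpath} gives $t(s,v)\ge t(s,a)+t(a,v)-16K^3g$. Together with \eqref{eq:H}, these yield
\[
H(v)-H(a)\ge t(a,v)-Ag,
\]
which proves \eqref{eq:mono}. Now follow the $M$-path from $v$ toward $a$ until it first reaches distance at least $d(a,v)$ from $v$. The edges traversed have total length at least $d(a,v)$, and each starts in $B(v,d(a,v))$. Therefore $t(a,v)+\mu^*(B(v,d(a,v)))\ge d(a,v)$, which proves \eqref{eq:slope}.

\emph{Constraint \eqref{eq:nojump}.} Let $P$ be the $M$-path from $s$ to $v$. A marked point is within $t$-distance $2K^2g$ of a separating point, and so within $t$-distance $10K^3g$ of $P$ by Lemma~\ref{lem:nearpath}. Thus the narrow edges between $x$ and $x'$ that are not on $P$ have total length at most $20K^3g$.

Let $e$ be a narrow edge between $x$ and $x'$ that is on $P$. The part of the chain from $x$ to $x'$ has a point within $M$-distance $Kg$ of both ends of $e$. The ends of $e$ separate $v$ from $s$, so this point is marked and must be $x$ or $x'$. Such edges therefore have total length at most $2Kg$. Hence $t(x,x')\le22K^3g$, and $H(x')-H(x)\le42K^3g\le Ag$.
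\end{proof}

\subsection{Fitting a Tree Metric: Rounding Algorithm}

Let $(h,\mu)$ be an optimal solution. The \emph{value} of a step $xy$ is $\min\{h(x),h(y)\}-\Lambda\,d(x,y)$. For $u\ne v$, let $m(u,v)$ be the maximum, over chains from $u$ to $v$, of the least value of a step. Put $m(u,u)=h(u)$. All these numbers can be read off a maximum spanning tree. Define
\[
\tau(u,v)=h(u)+h(v)-2m(u,v).
\]
We have $m(u,v)\le\min\{h(u),h(v)\}$ and $m(u,v)\ge\min\{m(u,x),m(x,v)\}$ for all $x$. So we can give each $u$ a half-line $(-\infty,h(u)]$ and glue the half-lines of $u$ and $v$ up to height $m(u,v)$. The result is a tree in which the tips are at the distances $\tau$.

The one-step chain shows that $\tau\le(L+2\Lambda)d\le3\Lambda d$, which is property (i). For $u\neq v$, the first and last steps show that $\tau(u,v)$ is at least $2\Lambda$ times the minimum distance. Finally, Fact~\ref{fact:sep}, constraint \eqref{eq:lip}, and $\Lambda\ge LK$ give
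\begin{equation}\label{eq:barrier}
m(u,v)\le h(a)\qquad\text{whenever $a$ separates $u$ from $v$.}
\end{equation}

We first show that points close in $\tau$ are joined by short steps. A chain of high value may take long steps at a great height, and the proof cuts these excursions out.

\begin{lemma}\label{lem:connected}
If $g_0$ is a level and $\tau(u,v)\le Ag_0$, then $u$ and $v$ are in the same $g_0$-component.
\end{lemma}
\begin{proof}
Shift the heights so that $m(u,v)=0$. Then $h(u),h(v)\le Ag_0$. We prove the following for each level $g\ge g_0$, by downward induction:
\begin{quote}
There is a $g$-chain from $u$ to $v$ in which every step $pq$ with $\min\{h(p),h(q)\}\le10Ag$ has length at most $\min\{h(p),h(q)\}/\Lambda$.
\end{quote}
For $g=g_{\max}$, take a chain that attains $m(u,v)$. Now suppose we have such a chain for some $g>g_0$. Let $C$ be its $g$-component, let $s=s(C)$, and put $\epsilon=10Ag/\Lambda$. Note that $6K^2\epsilon\le g/2$. Either $u=s$, or \eqref{eq:mono} applies to $u$ with $a=s$. In both cases $h(s)\le2Ag$.

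Call $a$ a \emph{gate} if $6Ag\le h(a)\le8Ag$. Its \emph{pocket} $\Pi_a$ is the set of points that it separates from $s$. We need three observations.
\begin{enumerate}
\item Neither $u$ nor $v$ is in a pocket. Indeed, by \eqref{eq:mono} the points of $C$ in a pocket have height at least $5Ag$.
\item Every $y\in C$ with $h(y)>10Ag$ is in a pocket. By \eqref{eq:nojump}, the marked chain from $s$ to $y$ has a marked point of height between $6.5Ag$ and $7.5Ag$. Some point within $Kg$ of it separates $y$ from $s$, and this point is a gate because $LKg=Ag/2$.
\item If a step of our chain enters or leaves $\Pi_a$, then both its ends are within $2K\epsilon$ of $a$. By Fact~\ref{fact:sep} one end is within $Kg$ of $a$, so it has height at most $8.5Ag$. The step therefore has length at most $\epsilon$, and we apply Fact~\ref{fact:sep} again.
\end{enumerate}

A \emph{visit} to a gate $a$ is a maximal run of consecutive chain points in $\Pi_a$. Consider a maximal run of chain points in the union of all pockets. Let $p$ be the point just before it and $q$ the point just after it. Cover the run by a minimal family of visits, and let $a_1,\dots,a_k$ be their gates in order along the chain. By the third observation, $d(p,a_1)$ and $d(a_k,q)$ are at most $2K\epsilon$.

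We claim that consecutive gates $a=a_i$ and $a'=a_{i+1}$ satisfy $d(a,a')\le6K^2\epsilon$. By minimality, the step that leaves the visit to $a$ ends in $\Pi_{a'}$, and the step that enters the visit to $a'$ starts in $\Pi_a$. So each of the two gates is within $2K\epsilon$ of a point in the other's pocket. Let $z$ be the first point of the whole chain within $2K\epsilon$ of either gate, say of $a$; the other case is symmetric. By the first and third observations, $z\notin\Pi_{a'}$. Let $y\in\Pi_{a'}$ be within $2K\epsilon$ of $a$. Then $a'$ separates $z$ from $y$, and $d(z,y)\le4K\epsilon$. So $a'$ is within $4K^2\epsilon$ of $z$ or $y$, which proves the claim.

Replace each such run by its sequence $a_1,\dots,a_k$. The new steps have length at most $g/2$. Their ends have height at least $6Ag-2LK\epsilon>5Ag$, so the statement for level $g/2$ asks nothing more of them. Each remaining old step joins two points outside all pockets, which have height at most $10Ag$ by the second observation. It thus has length at most $\epsilon\le g/2$ and still satisfies the required bound. This completes the induction.
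\end{proof}

Now fix a power of two $r$ for which an $r$-collapsed pair exists. The bounds on $\tau$ and on the diameter show that $g=r/A$ is a level. Let $\nu=\mu+\mu^*$, so $\nu(X)\le4Z$. Call a point $x$ \emph{heavy} if $\nu(B(x,10r))\ge r/2$.

\begin{lemma}\label{lem:heavy}
Suppose $\tau(u,v)\le r$, and let $P$ be the $M$-path from $u$ to $v$. The narrow edges of $P$ have length at most $r/128$. Moreover, $P$ has a vertex $b$ such that every vertex of $P$ is heavy or within $10r$ of $b$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:connected}, $u$ and $v$ lie in one $g$-component $C$. Lemma~\ref{lem:basic}(b) then bounds the narrow edges by $Kg\le r/128$. Let $s=s(C)$, and let $b$ be the vertex where the $M$-path from $s$ meets $P$.

Suppose some vertex $x$ of $P$ is not heavy and has $d(x,b)>10r$. By symmetry, say $x$ lies between $u$ and $b$. Walk along $P$ from $x$ toward $b$. The wide edges with an end in $B(x,10r)$ have total length less than $r/2$. So the walk meets a narrow edge $e$ that starts at a point $a$ with $d(x,a)<r/2$. It later reaches a first vertex at distance at least $7r$ from $x$, and this distance is less than $7.5r$. From there it meets a narrow edge $e'$ that starts at a point $a'$ with $6.5r<d(x,a')<8r$. Both $e$ and $e'$ have $u$ on one side and $s,v$ on the other.

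By Lemma~\ref{lem:basic}(b), some $z\in C$ is within $M$-distance $Kg$ of $a$. The $M$-path from $z$ to $a$ is too short to contain $e'$, so $a'$ separates $z$ from $s$. Also $5.9r<d(a',z)<8.6r$, so $B(z,d(a',z))\subseteq B(x,10r)$. Constraint \eqref{eq:slope} gives
\[
h(z)-h(a')\ge5.9r-r/2-r=4.4r.
\]
On the other hand, \eqref{eq:lip} and \eqref{eq:mono} give $h(z)\le h(a)+r/2\le h(u)+1.5r$. By \eqref{eq:barrier}, $h(a')\ge m(u,v)\ge h(u)-r$. Hence $h(z)-h(a')\le2.5r$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fit}]
It remains to construct $D_r$. Let $W$ be the set of points that belong to $r$-collapsed pairs. Choose a maximal $N'\subseteq W$ with pairwise distances greater than $82r$, and map each $u\in W$ to a point $u'\in N'$ within $82r$. Let $D_r$ be a $2$-approximate Steiner forest \cite{AKR} that connects $u'$ to $v'$ for every $r$-collapsed pair $u,v$. Property (ii) is immediate. Only polynomially many values of $r$ have collapsed pairs.

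For (iii), let $N$ be a maximal set of heavy points with pairwise distances greater than $20r$. Their balls of radius $10r$ are disjoint, so $|N|\,r\le8Z$.

Let $u,v$ be $r$-collapsed, and take $P$ and $b$ from Lemma~\ref{lem:heavy}. Since $d(u,v)>20r$, the path $P$ has a heavy vertex. Hence $N\neq\emptyset$ and $r\le8Z$. An edge of $P$ with a non-heavy end has length less than $r/2$, and all non-heavy vertices of $P$ are within $10r$ of $b$. It follows that two consecutive heavy vertices of $P$ are joined by a wide edge or are within $21r$ of each other. Likewise, $u$ is within $21r$ of the first heavy vertex and $v$ is within $21r$ of the last. In particular, every point of $W$ is within $41r$ of $N$, so $|N'|\le|N|$.

Form a graph on $N\cup N'$ as follows. Join all pairs at distance at most $123r$. For each wide edge $xy$ with both ends heavy, join the points of $N$ nearest to $x$ and to $y$; this edge has length at most $d(x,y)+40r$. By the previous paragraph, the graph connects $u'$ to $v'$ for every collapsed pair. A spanning forest of it has fewer than $2|N|$ edges, so its length is at most $246|N|\,r+Z=O(Z)$. Therefore $w(D_r)=O(Z)$.
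\end{proof}

\section{Minimum-Distortion Embedding into Trees}\label{sec:embed}

We use the following theorem to remove vertices that are not in $X$.

\begin{theorem}[Gupta \cite{Gupta}]\label{thm:gupta}
Given a tree metric $t_0$ on $X$, one can compute in polynomial time a tree $T'$ with vertex set $X$ and edge weights $\ell$ whose distances satisfy $t_0\le\ell\le8t_0$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:embed}]
Apply Theorem~\ref{thm:gupta} to an optimal tree metric, and give each edge its length in $d$. This shortens the edges, so we obtain a spanning tree $M$ of stretch at most $8c$. Let $K$ be the power of two in $[8c,16c)$. All edges of $M$ are $K$-narrow, so Theorem~\ref{thm:fit} applies with $Z=0$ and no pair is collapsed. Taking $\tau(u,v)\le r<2\tau(u,v)$ shows that $d\le40\tau$.

Now apply Theorem~\ref{thm:gupta} to $\tau$, and give each edge of the resulting tree $T$ its length in $d$. Then
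\[
d_T\le40\cdot8\tau\le960\Lambda\,d=O(c^5)\,d.
\]
A minimum spanning tree shows that $c<n$. The algorithm tries every power of two $K\le16n$ and returns the tree of least stretch. The LP is feasible for every $K$, with $h=0$ and $\mu$ large.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:line}]
The metric has tree distortion at most $c$, so Theorem~\ref{thm:embed} gives a tree $T$ of stretch $O(c^5)$. Then $d_T$ embeds into the line with distortion $c'=O(c^6)$. B\u{a}doiu et al.\ \cite{BCIS} give a polynomial-time algorithm that embeds any weighted tree of line distortion $c'$ into the line with distortion $(c')^{O(1)}$. We apply it to $T$.
\end{proof}

\section{Universal Steiner Tree}\label{sec:regret}

We now prove Theorem~\ref{thm:regret}. Throughout this section $K=4$, so $\Lambda$ is a constant. We first bound the wide edges of a minimum regret tree, and then turn the output of Theorem~\ref{thm:fit} into a spanning tree.

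\subsection{Universal Steiner Tree: Wide Edges Cause Regret}

\begin{lemma}\label{lem:wide}
If a spanning tree $M$ has regret $R$, then its $4$-wide edges have total length $Z=O(R\log n)$.
\end{lemma}
\begin{proof}
Root $M$ at $\rho$. For each wide edge $e$ there are a point $y$ below $e$ and a point $x$ on the other side such that the downward path that starts with $e$ and ends at $y$ is longer than $4d(x,y)$. Go through the wide edges from the top down, and select this path whenever $e$ is not on a previously selected path. The selected paths $\sigma_i$, with their pairs $x_i,y_i$, cover the wide edges. They are edge-disjoint, because an earlier path that shared an edge with a later one would contain its first edge. Hence $\sum_iw(\sigma_i)\ge Z$ and $w(\sigma_i)>4d(x_i,y_i)$.

Fix a preorder of $M$. Each $x_i$ precedes the subtree below the first edge of $\sigma_i$ either in this preorder or in the one obtained by reversing all lists of children. Keep the class with the larger total length, which is at least $Z/2$, and use its preorder.

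At each internal vertex, call the edge to one largest child subtree \emph{major} and the other child edges \emph{minor} \cite{ST}. A root path has at most $\log_2n$ minor edges. Write $\sigma_i=f_1\cdots f_k$ from the top. Choose $j$ so that $f_1\cdots f_j$ and $f_j\cdots f_k$ each have at least half its length. If $f_2,\dots,f_j$ are all major, let $\sigma_i'=f_1\cdots f_j$. Otherwise let $\sigma_i'=f_j\cdots f_k$.

Say that $\sigma_i'$ \emph{hits} a point $z$ if the root path of $z$ contains an interior vertex of $\sigma_i'$ but not all of $\sigma_i'$. It hits neither $x_i$ nor $y_i$. We claim that each $z$ is hit by at most $q=2\log_2n+1$ paths. For a path of the first kind, the root path of $z$ ends in its interior or leaves its interior by a minor edge. For a path of the second kind, the root path of $z$ contains a minor edge of $\sigma_i$. The claim follows from edge-disjointness.

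Sample each index independently with probability $1/(4q)$. Keep a sampled index $i$ if no sampled path hits $x_i$ or $y_i$. Each index is kept with probability at least $1/(8q)$. So there is a set $I$ with $\sum_{i\in I}w(\sigma_i)\ge Z/(16q)$ such that no $\sigma_i'$ with $i\in I$ hits a point of $S=\{x_i,y_i:i\in I\}$.

Consider the union of the root paths of $S$. It contains each $\sigma_i'$ with $i\in I$, and the interior vertices of these paths have degree two and are not in $S$. Delete the edges and interior vertices of these paths, and add the edges $x_iy_i$. After the deletion, every piece other than the root's has the lower end of some $\sigma_i'$ as its top vertex, and it contains $y_i$. The edge $x_iy_i$ joins it to a piece whose top vertex is earlier in the preorder. So the result is connected, and
\[
R\ge M(S)-\opt(S)\ge\sum_{i\in I}\big(w(\sigma_i')-d(x_i,y_i)\big)\ge\frac14\sum_{i\in I}w(\sigma_i)\ge\frac{Z}{64q}.\qedhere
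\]
\end{proof}

\subsection{Universal Steiner Tree: Building the Tree}

Let $Z=O(\mr\log n)$ be the length of the wide edges of a minimum regret tree. Compute $\tau$ and the forests $D_r$ by Theorem~\ref{thm:fit}. Apply Theorem~\ref{thm:gupta} to $\tau$ to obtain $(T',\ell)$, and root $T'$ at $\rho$. Then $\tau\le\ell\le24\Lambda d$.

For a power of two $r_0$, let
\[
\Phi(r_0)=\sum_{r\ge r_0}w(D_r)+\sum_{e\in T'}\max\{0,\,r_0-\ell(e)\}.
\]
Choose $r_0$ to minimize $\Phi$. It suffices to search from just below the least positive value of $\tau$ to just above the diameter of $d$. If $Z=0$, the minimum is $0$. Otherwise consider the value in $(Z/2n,\,Z/n]$. For it the second sum is at most $Z$, and the first has $O(\log n)$ nonzero terms, each $O(Z)$. In both cases $\Phi(r_0)=O(Z\log n)$.

Let $D$ be a spanning forest of $\bigcup_{r\ge r_0}D_r$, and put $\lambda_e=\max\{\ell(e),r_0\}$. Consider an edge $e=up$ of $T'$, where $p$ is the parent. Call $e$ \emph{direct} if $d(u,p)\le329\lambda_e$. Otherwise, apply Theorem~\ref{thm:fit}(ii) with $\lambda_e\le r<2\lambda_e$. It gives a component $Q$ of $D$ within $164\lambda_e$ of both $u$ and $p$. We have $w(Q)>\lambda_e$, since $e$ is not direct. We call $Q$ the \emph{relay} of $e$.

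\paragraph{The Algorithm.}
We grow $T$ by adding whole components of $D$, each through one edge called its \emph{link}. Start with the component of $\rho$. Process the edges $e=up$ of $T'$ from the top down, so that $p$ is already in $T$. If $u$ is in $T$, do nothing. Otherwise:
\begin{itemize}
\item If $e$ is direct, add the component of $u$ through the link $up$.
\item If $e$ has a relay $Q$ that is not yet in $T$, add $Q$ through the shortest edge from $Q$ to $p$. Then, whether or not $Q$ was new, if $u$ is still not in $T$, add its component through the shortest edge from $u$ to $Q$.
\end{itemize}
We say that $u$ is the \emph{anchor} of the components added in this step, and that $e$ is the \emph{label} of their links. The result is a spanning tree. Each $e$ labels at most two links, and each has length at most $329\lambda_e$.

\begin{proof}[Proof of Theorem~\ref{thm:regret}]
The \emph{entries} of a component $Q$ are its own points and the lower ends of the edges that it relays. Every entry is within $164\,w(Q)$ of $Q$. So any two entries are within $\ell$-distance $\kappa\,w(Q)$ of each other, where $\kappa=329\cdot24\Lambda$. The anchor of $Q$ is one of its entries.

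Let $E(z)$ be the set of edges on the $T'$-path from $z$ to $\rho$. For a non-root component $Q$ with anchor $u$, let $Y_Q$ consist of the edges of $E(u)$ with both ends within $\ell$-distance $\kappa\,w(Q)$ of $u$. Then $\ell(Y_Q)\le\kappa\,w(Q)$, and
\begin{equation}\label{eq:entry}
E(u)\subseteq E(z)\cup Y_Q\qquad\text{for every entry $z$ of $Q$.}
\end{equation}

Fix $S$, and let $E_S=\bigcup_{v\in S}E(v)$ and $E^*=E_S\cup\bigcup_QY_Q$. Call a component \emph{covered} if it has an entry $z$ with $E(z)\subseteq E^*$. Every component that meets $S$ is covered.

Let $Q$ be a covered non-root component with anchor $u$. By \eqref{eq:entry}, $E(u)\subseteq E^*$, so the label of $Q$'s link is in $E^*$. This link leads to a component that has $u$ or its parent as an entry, and that component is therefore covered too. By induction, every link on a $T$-path from $S$ to $\rho$ has its label in $E^*$. Hence
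\[
T(S)\le w(D)+658\sum_{e\in E^*}\lambda_e\le658\,\ell(E_S)+O(\Phi(r_0)).
\]
Replacing each edge of an optimal Steiner tree by its path in $T'$ gives a connected subgraph containing $S\cup\{\rho\}$. So $\ell(E_S)\le24\Lambda\cdot\opt(S)$. Since $\Phi(r_0)=O(Z\log n)=O(\mr\log^2n)$, the theorem follows.
\end{proof}

\section{Future Directions}

Theorem~\ref{thm:regret} loses one logarithm in Lemma~\ref{lem:wide} and another by repairing each scale separately. Clustering admits constant $\alpha$ and $\beta$ together \cite{GMP}. \emph{Does universal Steiner tree admit an $(O(1),O(1))$-approximation?}

Our method does not cover universal TSP. Points on a circle have a tour with no regret, yet they are far from every tree metric, so Lemma~\ref{lem:wide} has no direct analogue. \emph{Can $\alpha$ be made constant for TSP with polylogarithmic $\beta$?}

Finally, we have not optimized the exponent in Theorem~\ref{thm:embed}. \emph{Can the tree distortion of a general metric be approximated within a constant factor, as it can for unweighted graphs?}

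\end{document}
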